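\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ee}{\mathbf e}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\adj}{\operatorname{adj}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The Brjuno threshold for localization]{The Brjuno threshold for localization of lattice quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove arithmetic Anderson localization for $\varepsilon\Delta+\cos2\pi(\theta+n\cdot\omega)$ on $\Z^d$, for every Brjuno vector $\omega$ and small $\varepsilon$, and we show that the Brjuno condition is sharp when $d\ge2$. If one component of $\omega$ is not a Brjuno number and another is Diophantine, then continuous spectrum is present for every $\varepsilon>0$ and every $\theta$. Thus, for every irrational $\alpha$ and almost every $\omega'$, the operator with frequency $(\alpha,\omega')$ is localized for small $\varepsilon$ if and only if $\alpha$ is a Brjuno number. For Brjuno frequencies, small hopping and any analytic potential taking each value at most $m$ times, we also prove that the integrated density of states is $\frac1m$-H\"older continuous, in finite volume and with no loss in the exponent.
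\end{abstract}
\maketitle

\section{Introduction}

We study the quasi-periodic operators
\begin{equation}\label{gen}
H(\theta)=W+v(\theta+n\cdot\omega)\delta_{n,n'}\quad\text{on }\ell^2(\Z^d).
\end{equation}
Here $v$ is a nonconstant real analytic function on $\T=\R/\Z$, and $W$ is a self-adjoint convolution with exponentially decaying kernel $W(n)$. The numbers $1,\omega_1,\dots,\omega_d$ are always rationally independent, so the spectrum $\Sigma$ does not depend on $\theta$. The basic example is
\begin{equation}\label{cos}
H(\theta)=\varepsilon\Delta+\cos2\pi(\theta+n\cdot\omega)\delta_{n,n'},\qquad\varepsilon>0,
\end{equation}
where $\Delta(n,n')=1$ for nearest neighbors and $0$ otherwise. For $d=1$ this is the almost Mathieu operator.

Anderson localization means pure point spectrum with exponentially decaying eigenfunctions. For cosine type potentials and small hopping it goes back to Sinai \cite{Sin87} and Fr\"ohlich--Spencer--Wittwer \cite{FSW90} on $\Z$, and to Chulaevsky--Dinaburg \cite{CD93} on $\Z^d$. For Diophantine $\omega$, Ge--You \cite{GY20} obtained an explicit set of phases, and Ge--You--Zhou \cite{GYZ24} allowed exponentially resonant ones. Cao--Shi--Zhang \cite{CSZ22} extended Bourgain's Green's function method \cite{Bou00} to $\Z^d$. They proved arithmetic localization for \eqref{cos} under the weaker condition
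\begin{equation}\label{russ}
\|n\cdot\omega\|\ge\gamma e^{-|n|^\tau}\quad(n\ne0),\qquad 0<\tau<1 .
\end{equation}
Recently, localization for almost every $\theta$ was proved for all analytic $v$ in \cite{CSZ26} and \cite{LWYZ26}, again for Diophantine $\omega$.

For the cosine potential and Diophantine $\omega$, the integrated density of states (IDS) is $\frac12$-H\"older continuous, by \cite{Amo09,AJ10} and duality. The finite volume estimates of \cite{Bou00,CSZ22} give every exponent below $\frac12$. When $v-E$ has at most $m$ zeros, exponents below $\frac1m$ were obtained for Diophantine $\omega$, in increasing generality, in \cite{GS08,GYZ22,CSZ26,LWYZ26}. Ye--You \cite{YY26} showed that $\frac1m$ cannot be exceeded in general. To our knowledge the endpoint had not been reached for $m>2$.

\subsection{The frequency problem}
Let $q_k$ be the continued fraction denominators of an irrational $\alpha$, and put
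\[
\beta(\alpha)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k},\qquad \Br(\alpha)=\sum_{k\ge0}\frac{\log q_{k+1}}{q_k}.
\]
One calls $\alpha$ a Brjuno number if $\Br(\alpha)<\infty$. For $d=1$ and almost every $\theta$, the operator \eqref{cos} is localized if $\log\frac1{2\varepsilon}>\beta(\omega)$, and it is not if $\log\frac1{2\varepsilon}<\beta(\omega)$ \cite{AYZ17,JL18}. The Brjuno sum plays no role there.

For $d\ge2$ the corresponding question is: \emph{for which $\omega$ is \eqref{cos} localized when $\varepsilon$ is small?} Bourgain \cite{Bou02} showed that for each $\varepsilon$ localization fails on a set of frequencies of positive measure, but this set depends on $\varepsilon$. Reducibility under the Brjuno condition was proved by Chavaudret--Marmi \cite{CM12}, with an arithmetic condition on the rotation number, so it does not reach all energies. Hou--Wang--Zhou \cite{HWZ20} found absolutely continuous spectrum for the dual operator when one component of $\omega$ is allowed to be Liouville. They also report a counterexample of Avila--Jitomirskaya for much more Liouville frequencies. One might therefore expect the one-dimensional criterion to survive. We show that it does not, and that the Brjuno sum takes the place of $\beta$.

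\subsection{Main results}
Write $|n|=\sum_i|n_i|$ and
\[
\Psi(K)=\max_{0<|n|\le K}\|n\cdot\omega\|^{-1},\qquad \B_K=\sum_{2^i\ge K}2^{-i}\log\Psi(2^i),\qquad \B(\omega)=\B_1 .
\]
The vector $\omega$ is \emph{Brjuno} if $\B(\omega)<\infty$. Let $m_v$ be the largest number of solutions of $v(\theta)=E$ in $\T$, counted with multiplicity, over all real $E$. Put $\|W\|_h=\sum_n|W(n)|e^{h|n|}$. Our smallness assumption is that, for some $h>0$ and some $K\in\{1,2,4,\dots\}$,
\begin{equation}\label{small}
h_*:=h-C_0\B_K>0,\qquad \|W\|_h\le e^{-C_0K\B_K},
\end{equation}
where $C_0$ is a large constant depending only on $v$. If $\omega$ is Brjuno, then $\B_K\to0$, so \eqref{small} holds for all small multiples of any exponentially decaying kernel. For \eqref{cos} we take $K=1$ and $h=\log\frac1{2d\varepsilon}-C_0\B(\omega)$. Then \eqref{small} becomes
\begin{equation}\label{smallcos}
h_*=\log\frac1{2d\varepsilon}-2C_0\B(\omega)>0,
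\end{equation}
with an absolute constant $C_0$.

\subsubsection{A quantitative normal form}
The next statement replaces the Green's function estimates of \cite{CSZ22}. It says that, at any precision, the resonances are described by at most $m_v$ complex numbers.

\begin{thm}\label{NF}
Assume \eqref{small}. For $E\in\Sigma$ and $0<\eta<1$ there is a matrix $\tilde A$ of size $m\le m_v$ such that, for every $\theta$,
\[
\mathcal T'(H(\theta)-E)=\Big(\bigoplus_{n\in\Z^d}\big(e^{2\pi i(\theta+n\cdot\omega)}-\tilde A\big)+\mathcal E\Big)\mathcal T .
\]
Here $\|\mathcal E\|\le\eta$, and the operators $\mathcal T,\mathcal T':\ell^2(\Z^d)\to\ell^2(\Z^d;\C^m)$ satisfy $\|\mathcal T'\|\le\eta^{-o(1)}$ and $\|\mathcal Tu\|\ge\eta^{o(1)}\|u\|$ as $\eta\to0$.
\end{thm}

Theorem \ref{ind} gives the full version, with exponential weights.

\subsubsection{Localization and H\"older continuity}
Define
\[
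\delta(\theta,\omega)=\limsup_{|n|\to\infty}\frac{-\log\|2\theta+n\cdot\omega\|}{|n|},
\]
which vanishes for almost every $\theta$.

\begin{thm}\label{AL}
Assume \eqref{small}. Suppose that $v$ and $W$ are even and that $m_v=2$, as in \eqref{cos}. If $\delta(\theta,\omega)<h_*$, then $H(\theta)$ has pure point spectrum, and every eigenfunction satisfies
\[
\limsup_{|n|\to\infty}\frac{\log|u(n)|}{|n|}\le-\big(h_*-\delta(\theta,\omega)\big).
\]
\end{thm}

Let $H_N(\theta)$ be the restriction of $H(\theta)$ to $\Lambda_N=[-N,N]^d\cap\Z^d$.

\begin{thm}\label{Hol}
Assume \eqref{small}. There is $C=C(v)$ such that, for every $\eta>0$ and all sufficiently large $N$,
\[
\sup_{\theta\in\T,\,E\in\R}\frac{\#\{\text{eigenvalues of }H_N(\theta)\text{ in }[E-\eta,E+\eta]\}}{\#\Lambda_N}\le C\eta^{1/m_v}.
\]
In particular, the IDS is H\"older continuous with exponent $1/m_v$.
\end{thm}

\subsubsection{Sharpness of the Brjuno condition}

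\begin{thm}\label{neg}
Let $d\ge2$ and $0<\varepsilon\le1$, and let $H(\theta)$ be given by \eqref{cos}. Suppose that $\|k\omega_2\|\ge\gamma|k|^{-\nu}$ for all integers $k\ne0$. There is $C=C(d,\gamma,\nu)$ such that, if
\[
\Br(\omega_1)>C\big(1+\log\tfrac1\varepsilon\big),
\]
then there is an open interval containing $\max\Sigma$ in which no $H(\theta)$, $\theta\in\T$, has an eigenvalue. In particular, every $H(\theta)$ has nontrivial continuous spectrum.
\end{thm}

For $\varepsilon>\frac12$ the conclusion holds for all $\omega$, by Herman's inequality; see Section \ref{secneg}. Now fix any irrational $\alpha$. For almost every $\omega'\in\T^{d-1}$, the vector $\omega=(\alpha,\omega')$ satisfies, for some $\gamma,\nu>0$,
\begin{equation}\label{rel}
\|n\cdot\omega\|\ge\gamma|n|^{-\nu}\quad\text{whenever }(n_2,\dots,n_d)\ne0 .
\end{equation}

\begin{cor}\label{iff}
Let $d\ge2$ and let $\omega=(\alpha,\omega')$ satisfy \eqref{rel}. There is $C=C(d,\gamma,\nu)$ such that the following hold for \eqref{cos}.
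\begin{itemize}
\item[(i)] If $\log\frac1\varepsilon\ge C(1+\Br(\alpha))$, then $H(\theta)$ is Anderson localized whenever $\delta(\theta,\omega)=0$.
\item[(ii)] If $\log\frac1\varepsilon\le C^{-1}\Br(\alpha)-C$, then no $H(\theta)$ has pure point spectrum.
\end{itemize}
Thus localization holds for small $\varepsilon$ if and only if $\alpha$ is a Brjuno number.
\end{cor}

We add some comments.
\begin{itemize}
\item[(1)] Condition \eqref{russ} implies the Brjuno condition, and the phases allowed in \cite{CSZ22} have $\delta=0$. So Theorems \ref{AL} and \ref{Hol} contain the localization and H\"older theorems of that paper. A phase condition of our type appears in \cite{GYZ24} for Diophantine $\omega$.
\item[(2)] If $\log q_{k+1}\sim q_k/k$, then $\beta(\alpha)=0$ and $\Br(\alpha)=\infty$. With \eqref{rel} this gives frequencies with $\log\Psi(K)=o(K)$ for which localization fails at every $\varepsilon>0$. This cannot happen for $d=1$.
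\item[(3)] Theorem \ref{Hol} removes the loss in the exponent of \cite{GYZ22,CSZ26,LWYZ26}, and it weakens their Diophantine condition. The exponent is optimal, as the example $W=0$, $v=(1-\cos2\pi\theta)^{m/2}$ with $m$ even shows. See \cite{YY26} for examples with nonzero hopping.
\item[(4)] We prove necessity of the Brjuno condition only in the setting of Theorem \ref{neg}, and we make no claim about every non-Brjuno vector. We do not know whether the condition is necessary in Theorem \ref{Hol}. Localization for general analytic $v$ at Brjuno frequencies is not treated here.
\end{itemize}

\subsection{Notations and structure of the paper}
We write $\ee(t)=e^{2\pi it}$, and $\|t\|=\operatorname{dist}(t,\Z)$ for real $t$. Constants $C,c$ may change from line to line. They depend only on $v$ in Sections \ref{secNF}--\ref{secHol} unless stated otherwise, and only on $d,\gamma,\nu$ in Section \ref{secneg}. Note that $\Psi\ge2$ and $K\B_K\ge1$, and that $\log\Psi(K)=o(K)$ for Brjuno vectors.

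Section 2 describes the method. Theorems \ref{NF}, \ref{AL}, \ref{Hol} and \ref{neg} are proved in Sections 3, 4, 5 and 6. The appendix contains two elementary matrix estimates.

\section{Key ideas of the proof}

Theorems \ref{NF}--\ref{Hol} rest on an almost reducibility scheme in the tradition of Eliasson \cite{Eli92}. Non-resonant modes are removed by a fixed point argument, as in Hou--You \cite{HY12}. Resonances are grouped by the pigeonhole principle, as in \cite{CSZ26}. The reduction of an analytic potential to a finite-dimensional cocycle is due to Ge--Jitomirskaya \cite{GJ} and Li--Wang--You--Zhou \cite{LWYZ26}; we obtain the version we need by a Weierstrass division. Two points allow us to go further.
\begin{itemize}
\item A resonance at $n$ is usually removed by a rotation, whose analytic norm is exponential in $|n|$. We do not perform this rotation. We let the entries of the normal form be monomials instead. A step at scale $K$ then costs only a power of $\Psi(CK)$, and the total loss of analyticity is a Brjuno sum.
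\item The conjugacy becomes large only after the normal form has split into blocks. From then on it cannot resemble a full Jordan block. This gain pays for the conjugacy and yields the endpoint exponent.
\end{itemize}

For Theorem \ref{neg} we work, like Bourgain \cite{Bou02}, at an edge of the spectrum. The heat kernel of \eqref{cos} has positive entries, so there are no cancellations. Positivity played a similar role for the semistandard map \cite{Dav94}, and our inequality is modeled on Yoccoz's theorem on Siegel disks \cite{Yoc95}. The assumption $d\ge2$ enters twice.
\begin{itemize}
\item The potential is almost periodic with period $q_k$ in the first direction. A particle can therefore choose among many moments to make each jump of length $q_k$. This lowers the decay rate of the heat kernel by $c\,q_k^{-1}\log q_{k+1}$. The second frequency restores the phase cheaply, so the gains from different $k$ add up.
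\item Once a jump is much more likely than a power of $1/q_{k+1}$, the dual Lyapunov exponent is positive at a finite scale. Dirichlet's theorem in two variables carries this to all scales.
\end{itemize}

\section{The quantitative normal form}\label{secNF}

We identify a scalar or matrix function $F(x)=\sum_n\hat F(n)\ee(n\cdot x)$ on $\T^d$ with the operator of convolution by $\hat F$. Put
\[
\|F\|_h=\sum_{a,b}\sum_n|\hat F_{ab}(n)|e^{h|n|},\qquad F^+=F(\cdot+\omega).
\]
This norm is submultiplicative. It dominates the supremum norm and the operator norm on $\ell^2$. Let $Z$ be multiplication by $z_n=\ee(\theta+n\cdot\omega)$. Then $ZF=F^+Z$, and hence
\begin{equation}\label{conj}
(Z-A)B=B^+\big(Z-(B^+)^{-1}AB\big).
\end{equation}

For $k=(k_1,\dots,k_m)\in(\Z^d)^m$ put $|k|=\max_a|k_a|$ and $\Phi_k=\operatorname{diag}(\ee(k_a\cdot\omega))$. Let $\M_k$ be the algebra of matrix functions
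\[
X_{ab}(x)=c_{ab}\,\ee((k_a-k_b)\cdot x),\qquad c_{ab}\in\C .
\]
Each $X(x)$ is conjugate to $X(0)$, so the characteristic polynomial of $X$ is constant. Moreover,
\begin{equation}\label{shift}
Y^+=\ee(n\cdot\omega)\,\Phi_kY\Phi_k^{-1}\qquad\text{for }Y\in\ee(n\cdot x)\M_k .
\end{equation}
For $A\in\M_k$ put $\tilde A=\Phi_k^{-1}A(0)$. We call the eigenvalues of $\tilde A$ the \emph{multipliers} of $A$; they depend on $k$ as well. For a sequence $w:\Z^d\to\C^m$ put $w[n]=(w_a(n+k_a))_{a=1}^m$. Then
\begin{equation}\label{blocks}
\big((Z-A)w\big)[n]=\Phi_k(z_n-\tilde A)\,w[n].
\end{equation}

\subsection{The initial step}
Write $\iota u=(u,Zu,\dots,Z^{m-1}u)$.

\begin{lem}\label{div}
There are $c>0$ and finitely many open intervals $\mathcal I$ covering $[\min v-c,\max v+c]$, each with an integer $2\le m\le m_v$, with the following property. Let $E\in\mathcal I$, $h>0$ and $\|W\|_h\le c$. Then there are an $m\times m$ matrix function $A=A_0+F_0$, independent of $\theta$, and an operator $\mathcal Q$ with $\|\mathcal Q\|\le C$, such that
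\begin{equation}\label{comp}
(Z-A)\iota u=\big(0,\dots,0,\mathcal Q(H(\theta)-E)u\big)
\end{equation}
for all polynomially bounded $u$. The matrix $A_0$ is constant, its eigenvalues have modulus at least $\frac23$, and $\|A_0\|_h\le4^m$. Also $\|F_0\|_h\le C\|W\|_h$.
\end{lem}

\begin{proof}
Write $v(\theta)=\tilde v(\ee(\theta))$ and fix $E_0\in v(\T)$. The number $m$ of zeros of $\tilde v-E_0$ on the unit circle is even and positive. Choose $1<\rho\le\frac32$ so that $\tilde v$ is holomorphic near $\mathbb A=\{\rho^{-1}\le|z|\le\rho\}$ and $\tilde v-E_0$ has no other zeros in $\mathbb A$. For $E$ in a small interval $\mathcal I\ni E_0$, the function $\tilde v-E$ has exactly $m$ zeros in $\mathbb A$, and they stay away from $\partial\mathbb A$. Let $\chi$ be the monic polynomial with these zeros. Finitely many such intervals cover a neighborhood of $v(\T)$.

Let $\mathcal O$ be the algebra of continuous functions on $\mathbb A$ that are holomorphic inside, with the supremum norm. Every $\phi\in\mathcal O$ is uniquely of the form $\psi(\tilde v-E)+r$, with $\psi\in\mathcal O$ and $r$ a polynomial of degree less than $m$. Hermite's formula
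\[
r(z)=\frac1{2\pi i}\oint_{\partial\mathbb A}\frac{\phi(\zeta)}{\chi(\zeta)}\,\frac{\chi(\zeta)-\chi(z)}{\zeta-z}\,d\zeta
\]
and the maximum principle bound $\psi$ and the coefficients of $r$ by $C\|\phi\|$.

Let $S^n$ be convolution by $\delta_n$. Let $\mathfrak A$ be the space of formal series $\sum_nS^n\phi_n(Z)$ with $\phi_n\in\mathcal O$ and norm $\sum_ne^{h|n|}\|\phi_n\|$. The rule $\phi(Z)S^n=S^n\phi(\ee(n\cdot\omega)Z)$ makes it a Banach algebra. For each $\theta$ it acts on $\ell^2$ and on polynomially bounded sequences. Let $\mathfrak R\subset\mathfrak A$ consist of the sums $\sum_{l<m}a_lZ^l$ with scalar functions $a_l$, $\|a_l\|_h<\infty$.

Dividing each $\phi_n$ shows that $(\mathcal Q,\mathcal R)\mapsto\mathcal Q(\tilde v(Z)-E)+\mathcal R$ is an isomorphism $\mathfrak A\times\mathfrak R\to\mathfrak A$, with inverse bounded by $C$. Adding the small term $\mathcal QW$ preserves this. Therefore
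\begin{equation}\label{direct}
\mathfrak A=\mathfrak A\,(H-E)\oplus\mathfrak R,\qquad Z^m=\mathcal Q(H-E)+\sum_{l<m}a_lZ^l .
\end{equation}
Here $\|a_l-a_l^0\|_h\le C\|W\|_h$, where $\chi(z)=z^m-\sum_la_l^0z^l$. Let $A$ and $A_0$ be the companion matrices with last rows $(a_l)$ and $(a^0_l)$. Then \eqref{comp} is a restatement of the last identity.
\end{proof}

\subsection{The inductive statement}
Fix $\mathcal I$ and $m$ as in Lemma \ref{div}, and put $\sigma=\frac1{2m(m+2)}$.

\begin{thm}\label{ind}
Assume \eqref{small}. There are numbers $K_j$, $0<\eta_j\le\frac14$ and $0<\sigma_j\le\sigma$, with $\eta_{j+1}\le\eta_j^2$ and $\sigma_j\to0$, such that the following holds. For each $E\in\mathcal I$ and $j\ge0$,
\[
(B_j^+)^{-1}AB_j=A_j+F_j,\qquad A_j\in\M_{k^j},
\]
where $B_0=I$ and $k^0=0$. With all norms equal to $\|\cdot\|_{h_*}$, we have:
\begin{itemize}
\item[(a)] $\|F_j\|\le\eta_j$, $|k^j|\le K_j$, and the multipliers of $A_j$ have modulus at least $\frac12$.
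\item[(b)] $\|B_{j+1}^{\pm1}\|,\ \|A_{j+1}\|\le\eta_j^{-\sigma_j}$.
\item[(c)] $B_{j+1}=B_jP_j(I+Y_j)$ with $\det P_j$ constant. The matrix $A_j'=(P_j^+)^{-1}A_jP_j$ lies in $\M_{k^{j+1}}$, and $\|Y_j\|,\ \|A_{j+1}-A'_j\|\le\eta_j^{1/2}$.
\item[(d)] Either $P_j=I$ and $k^{j+1}=k^j$, or $A_j'$ is block diagonal with at least two blocks, up to the order of the coordinates. In the second case we call $j$ a \emph{splitting step}.
\end{itemize}
\end{thm}

\subsection{One step of the induction}
In the next two lemmas $h\ge0$ is arbitrary and $C_1\ge1$ depends only on $m$.

\begin{lem}\label{reblock}
Let $A\in\M_k$ with $|k|\le K$, $K\ge1$, have multipliers of modulus at least $\frac12$. Suppose that $\|A\|_h\le e^\ell$ and $4^m\Psi((8m)^mK)\le e^\ell$. Then there are an invertible $P\in\M_k$, a tuple $k'$ and $K'\in[4K,(8m)^mK]$ such that
\[
A'=(P^+)^{-1}AP\in\M_{k'},\qquad|k'|\le K'/4,\qquad\|P^{\pm1}\|_h,\ \|A'\|_h\le e^{C_1\ell}.
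\]
The multipliers $\lambda_a'$ of $A'\in\M_{k'}$ have the same moduli as those of $A$, and
\begin{equation}\label{nonres}
|\lambda'_a-\ee(n\cdot\omega)\lambda_b'|\ge e^{-\ell}\qquad\text{for all }a,b\text{ and }0<|n|\le K'.
\end{equation}
Either $P=I$ and $k'=k$, or $A'$ is block diagonal with at least two blocks.
\end{lem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_m$ be the multipliers of $A$. Form a graph $G_r$ on $\{1,\dots,m\}$ by joining $a$ and $b$ if $|\lambda_a-\ee(n\cdot\omega)\lambda_b|<e^{-\ell}$ for some $|n|\le(8m)^rK$. These graphs increase with $r$. So $G_r$ and $G_{r+1}$ have the same components for some $0\le r<m$. Put $K'=\frac12(8m)^{r+1}K$.

Choose a rooted spanning tree in each component of $G_r$ and add the vectors $n$ along its edges. This gives vectors $n_a$, equal to zero at the roots, with $|n_a|\le(m-1)(8m)^rK$. The numbers $\lambda'_a=\ee(-n_a\cdot\omega)\lambda_a$ in one component lie within $(m-1)e^{-\ell}$ of each other.

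If $a,b$ are in the same component, the left side of \eqref{nonres} is at least $2/\Psi(K')-(m-1)e^{-\ell}\ge e^{-\ell}$. If they are not, \eqref{nonres} holds because $|n+n_a-n_b|\le2K'$ and $a,b$ are not joined in $G_{r+1}$.

If all $n_a$ vanish, take $P=I$ and $k'=k$. Otherwise group the $\lambda_a$ according to the value of $n_a$; there are at least two groups. Taking $n=n_b-n_a$ in \eqref{nonres} shows that different groups are at distance at least $e^{-\ell}$. Let $\Pi_n\in\M_k$ be the Riesz projection of $\Phi_k^{-1}A$ for the group $\{\lambda_a:n_a=n\}$. We integrate the resolvent over the boundary of the union of the disks of radius $\frac12e^{-\ell}$ about this group. Lemma \ref{CH}(i) then gives $\|\Pi_n\|_h\le e^{C\ell}$.

Expand $1=\det\sum_n\Pi_n$ by linearity in each column. There are at most $m^m$ terms. Hence we can choose $n'_1,\dots,n'_m$ so that the matrix $P\in\M_k$, whose $b$-th column is that of $\Pi_{n'_b}$, has $|\det P|\ge m^{-m}$. By Lemma \ref{CH}(i), $\|P^{\pm1}\|_h\le e^{C\ell}$.

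Now $P^{-1}\Pi_nP$ is the coordinate projection onto $\{b:n'_b=n\}$. So $P^{-1}\Phi_k^{-1}AP$ is block diagonal, and its block labeled $n$ carries the group labeled $n$. By \eqref{shift}, $A'=\Phi_kP^{-1}\Phi_k^{-1}AP$ has the same block structure.

Put $k'_b=k_b+n'_b$. Within a block $k'_a-k'_b=k_a-k_b$, so $A'\in\M_{k'}$. Its multipliers with respect to $k'$ are the $\lambda'_a$. Finally, $|k'|\le m(8m)^rK=K'/4$.
\end{proof}

\begin{lem}\label{elim}
Let $A',k',K'$ be as in Lemma \ref{reblock}. There is $C_2=C_2(m)\ge C_1$ such that, if $\|F\|_h\le e^{-C_2\ell}$, then
\[
(I+Y^+)^{-1}(A'+F)(I+Y)=A'+G^0+G^1 .
\]
Here $G^0\in\M_{k'}$, all Fourier modes of $G^1$ have length greater than $K'/2$, and
\[
\|Y\|_h\le e^{C_2\ell}\|F\|_h,\qquad\|G^0\|_h+\|G^1\|_h\le2\|F\|_h .
\]
\end{lem}

\begin{proof}
The space of matrix functions is the $\ell^1$ direct sum of the spaces $\ee(n\cdot x)\M_{k'}$. Let $\Pi$ be the projection onto those with $0<|n|\le K'$. On the $n$-th space, \eqref{shift} gives
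\[
\mathcal LY:=Y^+A'-A'Y=\Phi_{k'}\big(\ee(n\cdot\omega)YA^\sharp-A^\sharp Y\big),\qquad A^\sharp=\Phi_{k'}^{-1}A'.
\]
The operator in parentheses acts on a space of dimension $m^2$. Its norm is at most $2e^{C_1\ell}$, and its eigenvalues are $\ee(n\cdot\omega)\lambda'_b-\lambda'_a$. By \eqref{nonres} and Lemma \ref{CH}(i), $\mathcal L$ has an inverse on the range of $\Pi$, of norm at most $\Xi=e^{C\ell}$.

The equation $(A'+F)(I+Y)=(I+Y^+)(A'+G)$ is equivalent to
\[
\mathcal LY+G=F+FY-Y^+G .
\]
Put $Y=\mathcal L^{-1}\Pi X$ and $G=X-\Pi X$. If $6\Xi\|F\|_h\le1$, then $X\mapsto F+FY-Y^+G$ is a contraction of the ball $\|X\|_h\le2\|F\|_h$. Its fixed point solves the equation, and $\|Y\|_h\le\frac13$. Let $G^0$ be the component of $G$ with $n=0$, and $G^1=G-G^0$. The Fourier modes of $G^1$ are of the form $n+k'_a-k'_b$ with $|n|>K'$, and $|k'_a-k'_b|\le K'/2$.
\end{proof}

\subsection{Proof of Theorems \ref{ind} and \ref{NF}}
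Put $\rho=4C_2$, and let $R\ge\max((8m)^m,2\rho)$ be a power of $2$ depending only on $m$. Define
\[
K_j=R^jK,\qquad\ell_j=\sum_{i=0}^j\rho^{j-i}\log\big(4^m\Psi(K_{i+1})\big).
\]
Then $\ell_{j+1}\ge\rho\ell_j$, and
\[
\sum_j\frac{\ell_j}{K_j}\le2\sum_i\frac{\log(4^m\Psi(K_{i+1}))}{K_i}\le C\B_K .
\]
Let $M_0$ be a large constant depending only on $m$. Since the series converges, there is a nondecreasing sequence $M_j\to\infty$, starting at $M_0$, with $\sum_jM_j\ell_j/K_j\le2M_0\sum_j\ell_j/K_j$. Put
\[
\eta_j=e^{-M_j\ell_j},\qquad\sigma_j=\rho/M_j,\qquad h_0=h,\qquad h_{j+1}=h_j-M_{j+1}\ell_{j+1}/K_j .
\]
Note that $\ell_0\le CK\B_K$. So if $C_0$ is large, \eqref{small} gives $h_j\ge h_*$ for all $j$, and $\|F_0\|_h\le\eta_0$.

We prove by induction that $|k^j|\le K_j$ and
\[
\|F_j\|_{h_j}\le\eta_j,\qquad\|A_j\|_{h_j},\ \|B_j^{\pm1}\|_{h_j}\le e^{\ell_j},
\]
together with the bound on the multipliers. This is true for $j=0$.

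Given step $j$, apply Lemma \ref{reblock} to $A_j$ with parameters $K_j,\ell_j,h_j$. This gives $P_j$, $A'_j$, $k^{j+1}$ and $K'$. Then apply Lemma \ref{elim} to $F=(P_j^+)^{-1}F_jP_j$, whose norm is at most $e^{2C_1\ell_j}\eta_j$. Put $Y_j=Y$, $A_{j+1}=A'_j+G^0$ and $F_{j+1}=G^1$. For $M_0$ large, $Y_j$, $G^0$ and $G^1$ have $h_j$-norm at most $\eta_j^{1/2}$. Since $K'\ge4K_j$,
\[
\|F_{j+1}\|_{h_{j+1}}\le e^{-(h_j-h_{j+1})K'/2}\le\eta_{j+1}.
\]
The $h_j$-norms of $A_{j+1}$ and $B_{j+1}^{\pm1}$ are at most $e^{\rho\ell_j}=\eta_j^{-\sigma_j}\le e^{\ell_{j+1}}$.

By Lemma \ref{CH}(ii), the smallest modulus of a multiplier drops by at most $C\eta_j^{1/(2m)-\sigma}\le C\eta_j^{1/(4m)}$ in this step. For $M_0$ large these drops sum to less than $\frac16$, so all moduli stay above $\frac12$. This proves Theorem \ref{ind}.

By \eqref{conj} and \eqref{comp}, the sequence $w=B_j^{-1}\iota u$ satisfies
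\begin{equation}\label{main}
(Z-A_j-F_j)w=(B_j^+)^{-1}\big(0,\dots,0,\mathcal Q(H(\theta)-E)u\big).
\end{equation}
Take the least $j$ with $\eta_j\le\eta$. For small $\eta$, part (b) gives $\|B_j^{\pm1}\|\le\eta^{-\sigma_{j-1}}$. Now \eqref{main} and \eqref{blocks} give Theorem \ref{NF}, with $\mathcal Tu=(w[n])_n$. \qed

\section{Arithmetic Anderson localization}

In this section $m=2$, and $v$ and $W$ are even. The next lemma plays the role of the symmetry of the two zeros in \cite{CSZ22}.

\begin{lem}\label{detone}
For all large $j$ we have $|\det A_j-1|\le C\|A_j\|_{h_*}\eta_j$.
\end{lem}

\begin{proof}
The substitution $S^n\mapsto S^{-n}$, $Z\mapsto Z^{-1}$ is an automorphism of $\mathfrak A$ that fixes $H-E$. Apply it to $Z^2-a_1Z-a_0\in\mathfrak A(H-E)$, and multiply on the left by $Z^2$. With $b_l(x)=a_l(-x-2\omega)$, we get $1-b_1Z-b_0Z^2\in\mathfrak A(H-E)$. Adding $b_0(Z^2-a_1Z-a_0)$ gives an element of $\mathfrak R$, which vanishes by \eqref{direct}. Hence $a_0b_0=1$.

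The two zeros of $\tilde v-E$ are invariant under $z\mapsto1/z$, and a zero at $\pm1$ has even order. So their product $-a_0^0$ equals $1$. Thus $\det A=-a_0=e^g$ with $g$ small and $g(x)+g(-x-2\omega)=0$. In particular $g$ has mean zero.

By Theorem \ref{ind}(c), $\det B_j$ has a continuous logarithm. Therefore $\det(A_j+F_j)=e^{g_j}$ with $g_j$ continuous and of mean zero. This function is within $C\|A_j\|_{h_*}\eta_j=o(1)$ of the constant $\det A_j$, whose modulus is at least $\frac14$. So $g_j$ is within $C\|A_j\|_{h_*}\eta_j$ of a fixed logarithm of $\det A_j$. Integrating proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AL}]
By Shnol's theorem (see \cite{Han19} for long-range operators), spectrally almost every $E$ admits a polynomially bounded solution $u\ne0$ of $H(\theta)u=Eu$. It suffices to prove the decay estimate for such $u$.

In this proof we write $h$ for $h_*$. Fix $\delta(\theta,\omega)<\delta<h$, and choose $N_0$ with
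\begin{equation}\label{phase}
\|2\theta+n\cdot\omega\|\ge e^{-\delta|n|}\qquad\text{for }|n|\ge N_0 .
\end{equation}
Let $N\to\infty$; constants and $o(N)$ terms may depend on all the fixed data. Take the least $j$ with $\eta_j\le e^{-10^5hN}$. By Theorem \ref{ind}(b), $B_j^{\pm1}$ and $A_j$ have norms at most $e^{o(N)}$. The sequence $w=B_j^{-1}\iota u$ satisfies $(Z-A_j)w=F_jw$, and
\begin{equation}\label{apriori}
|w(p)|\le e^{o(N)}(1+|p|)^C,\qquad|u(n)|\le e^{o(N)}\sup_pe^{-h|n-p|}|w(p)| .
\end{equation}
Apply the second bound at a fixed site where $u\neq0$. We find $p_0$ with $|p_0|=o(N)$ at which a component of $w$ has size at least $e^{-o(N)}$. The two components play symmetric roles below, so assume that $|w_1(p_0)|\ge e^{-o(N)}$.

\smallskip
{\bf Step 1: the $2\times2$ system.}
Put $\kappa=k^j_1-k^j_2$ and $(c_{ab})=A_j(0)$. Then $|c_{11}|,|c_{22}|\le e^{o(N)}$ and $|c_{12}|,|c_{21}|\le e^{-h|\kappa|+o(N)}$. If $|\kappa|>100N$, the off-diagonal terms contribute at most $e^{-60hN}$ to $(A_jw)(p)$ for $|p|\le N^2$, and to $\det A_j$. In that case we treat them as errors and replace $\kappa,c_{12},c_{21}$ by $0$.

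In both cases put $N'=N+|\kappa|\le101N$ and $\xi=e^{-50hN'}$. For $|p|\le2N'$ we then have
\begin{align}
(z_p-c_{11})w_1(p)-c_{12}w_2(p-\kappa)&=O(\xi),\label{e1}\\
(z_{p-\kappa}-c_{22})w_2(p-\kappa)-c_{21}w_1(p)&=O(\xi),\label{e2}\\
c_{11}c_{22}-c_{12}c_{21}&=1+O(\xi).\label{e3}
\end{align}
The last line is Lemma \ref{detone}. The determinant of the system \eqref{e1}--\eqref{e2} is $\ee(-\kappa\cdot\omega)(z_p-\lambda_1)(z_p-\lambda_2)$, where $\lambda_1,\lambda_2$ do not depend on $p$ and $\lambda_1\lambda_2=\ee(\kappa\cdot\omega)+O(\xi)$.

\smallskip
{\bf Step 2: the resonant sites.}
Call $p$ \emph{resonant} if $|p|\le2N'$ and $\max(|w_1(p)|,|w_2(p-\kappa)|)\ge e^{-2hN}$. The site $p_0$ is resonant. By Cramer's rule, if $p$ is resonant then $z_p$ is within $e^{-23hN'}$ of $\lambda_1$ or $\lambda_2$.

Suppose that $p\ne p_0$ is resonant. Then
\begin{equation}\label{sep}
|z_p-z_{p_0}|\ge1/\Psi(4N')\ge e^{-o(N)},
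\end{equation}
so $z_p$ and $z_{p_0}$ are close to different roots. Multiplying them gives $\|2\theta+(p+p_0-\kappa)\cdot\omega\|\le Ce^{-23hN'}$. Since $|p+p_0-\kappa|\le5N'$, condition \eqref{phase} forces $|p+p_0-\kappa|<N_0$. Thus $|p-\kappa|=o(N)$.

\smallskip
{\bf Step 3: decay.}
Fix $t>0$. We claim that
\begin{equation}\label{wdecay}
|w(p)|\le e^{-(h-\delta)|p|+htN+o(N)}\qquad\text{for }|p|\le2N .
\end{equation}
This is clear for entries that do not belong to a resonant site. By \eqref{apriori} it is also clear at sites of length at most $tN+o(N)$. By Step 2 it remains to treat the case $|\kappa|>tN$, and only the entries $w_2(p_0-\kappa)$ and $w_1(p)$ with $p\ne p_0$ resonant. These are located at distance $|\kappa|+o(N)$ from the origin.

Equation \eqref{e1} at $p_0$, and then \eqref{e3}, give
\[
|c_{11}-z_{p_0}|+|c_{22}-z_{p_0}^{-1}|\le e^{-h|\kappa|+o(N)}.
\]
By \eqref{phase} with $n=2p_0-\kappa$, it follows that $|z_{p_0-\kappa}-c_{22}|\ge e^{-\delta|\kappa|-o(N)}$. So \eqref{e2} gives $|w_2(p_0-\kappa)|\le e^{-(h-\delta)|\kappa|+o(N)}$. Similarly, \eqref{sep} gives $|z_p-c_{11}|\ge e^{-o(N)}$, and \eqref{e1} gives $|w_1(p)|\le e^{-h|\kappa|+o(N)}$. This proves \eqref{wdecay}.

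By \eqref{apriori} and \eqref{wdecay}, $|u(n)|\le e^{-(h-\delta-ht)N+o(N)}$ for $|n|=N$. Let $t\to0$ and $\delta\to\delta(\theta,\omega)$.
\end{proof}

\section{H\"older continuity of the IDS at the endpoint}\label{secHol}

We may assume that $0<\eta<1$. The eigenvalues of $H_N(\theta)$ lie in $[\min v-c,\max v+c]$. So, after doubling $\eta$, we may assume that $E$ lies in one of the intervals $\mathcal I$. It suffices to prove the bound with exponent $1/m$, where $m\le m_v$ is the integer attached to $\mathcal I$.

Let $j$ be the least index with $\eta_j\le\eta$, and put $\varkappa=\|B_j\|_{h_*}\|B_j^{-1}\|_{h_*}$. Let $s_{\min}$ denote the smallest singular value. For a constant $C'=C'(v)$, to be fixed below, set
\[
\mathcal S=\{z:\ |z|=1,\ s_{\min}(z-\tilde A_j)\le C'\varkappa\eta\}.
\]

\begin{lem}\label{arcs}
The set $\mathcal S$ is covered by $m$ arcs of length at most $C\eta^{1/m}$.
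\end{lem}

\begin{proof}
Let $z\in\mathcal S$. Let $d_-$ and $d_+$ be the smallest and the largest distance from $z$ to an eigenvalue of $\tilde A_j$. We must show that $d_-\le C\eta^{1/m}$. We have
\begin{equation}\label{adj}
d_-^{m-1}d_+\le|\det(z-\tilde A_j)|\le C'\varkappa\eta\,\|\adj(z-\tilde A_j)\| .
\end{equation}
If no step $i<j$ is splitting, then $\varkappa$ and $\|\tilde A_j\|$ are at most $C$ by Theorem \ref{ind}(c),(d). Hence $d_-^m\le C\eta$.

Otherwise let $i<j$ be the last splitting step. Put $\Xi=\eta_i^{-\sigma}$ and $\xi=\eta_i^{1/(2m)}$, so that $\Xi^{m+2}=\xi^{-1}$. By Theorem \ref{ind}(b)--(d), $\varkappa\le C\Xi^2$ and $\|\tilde A_j\|\le C\Xi$. Moreover, $\tilde A_j$ is within $C\eta_i^{1/2}$ of a block diagonal matrix $A^\circ$ with at least two blocks.

Each block of $\adj(z-A^\circ)$ contains as a factor the determinant of another block of $z-A^\circ$. It therefore contains a factor $z-\lambda$, with $\lambda$ an eigenvalue of $A^\circ$. By Lemma \ref{CH}(ii), $|z-\lambda|\le d_++C\Xi\xi$. It follows that
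\[
\|\adj(z-\tilde A_j)\|\le C\Xi^{m}(d_++\xi).
\]
So \eqref{adj} becomes $d_-^{m-1}d_+\le C\eta\,\xi^{-1}(d_++\xi)$. If $d_+\le\xi$, then $d_-^m\le C\eta$. If $d_+>\xi$, then $d_-^{m-1}\le C\eta/\xi\le C\eta^{1-1/m}$, because $\eta<\eta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hol}]
Choose $r\ge K_j$ so large that $\sum_{|n|>r}|W(n)|\le\eta$, and that the Fourier modes $|n|>r$ of $B_j^{-1}$ have total norm at most $(2\|B_j\|_{h_*})^{-1}$. By Theorem \ref{ind}(b), $r$ can be chosen independently of $E$, $\theta$ and $N$.

Let $V$ be the span of the eigenvectors of $H_N(\theta)$ with eigenvalues in $[E-\eta,E+\eta]$, extended by zero. For $u\in V$ put $w=B_j^{-1}\iota u$. Impose the following linear conditions:
\begin{itemize}
\item $u=0$ outside $\Lambda_{N-r}$;
\item $w[n]=0$ for all $n\in\Lambda_{N+r}$ with $z_n\in\mathcal S$.
\end{itemize}
We claim that they force $u=0$.

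The first condition gives $\|(H(\theta)-E)u\|\le2\eta\|u\|$. Also $\|u\|\le\|\iota u\|\le\|B_j\|_{h_*}\|w\|$. So \eqref{main} gives
\[
\|(Z-A_j)w\|\le\tfrac12C'\varkappa\eta\|w\|
\]
for a suitable $C'=C'(v)$, which we now fix. By the choice of $r$, the part of $w$ outside $\Lambda_N$ has norm at most $\frac12\|w\|$. Hence the blocks $w[n]$ with $n\in\Lambda_{N+r}$ have total norm at least $\frac12\|w\|$. If $w\ne0$, the second condition and \eqref{blocks} now give $\|(Z-A_j)w\|>\frac12C'\varkappa\eta\|w\|$. This contradiction proves the claim.

Counting the conditions, we obtain
\[
\dim V\le\#(\Lambda_N\setminus\Lambda_{N-r})+m\,\#\{n\in\Lambda_{N+r}:z_n\in\mathcal S\}.
\]
The points $n\cdot\omega$ are equidistributed, uniformly over arcs. By Lemma \ref{arcs}, the right side is at most $C\eta^{1/m}\#\Lambda_N$ for large $N$, uniformly in $\theta$ and $E$.
\end{proof}

\section{Absence of localization beyond the Brjuno condition}\label{secneg}

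In this section $H(\theta)$ is given by \eqref{cos}, with $d\ge2$ and $0<\varepsilon\le1$. Put
\[
E_*=\max\Sigma,\qquad\Gamma=2+2d+\log\tfrac1\varepsilon .
\]
The dual operator on $\ell^2(\Z)$ is
\[
(J_xf)(t)=\tfrac12\big(f(t+1)+f(t-1)\big)+V(x+t\omega)f(t),\qquad V(x)=2\varepsilon\sum_i\cos2\pi x_i .
\]
Let $L(E)$ be its Lyapunov exponent. We use one external result, due to Bourgain \cite{Bou05}: for a real analytic potential on $\T^d$ and any frequency vector, $L$ is a continuous function of $E$. The main work is to show that $L(E_*)=0$ implies $\Br(\omega_1)\le C\Gamma$.

\subsection{The heat kernel}
Put
\[
U^\theta_s=e^{s(H(\theta)-E_*)},\qquad p_s(n)=\inf_\theta U_s^\theta(0,n).
\]
The matrix $U_s^\theta$ is symmetric, its entries lie in $[0,1]$, and $U_s^\theta(a,b)=U_s^{\theta+a\cdot\omega}(0,b-a)$. In particular $p_s(-n)=p_s(n)$.

The off-diagonal entries of $H(\theta)$ are nonnegative, so the entries of $U_s^\theta$ increase with the potential. Comparison with the constant potential gives $p_1(n)\ge e^{-\Gamma}$ for $|n|\le1$. We thus have
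\begin{gather}
p_{s+s'}(n+n')\ge p_s(n)p_{s'}(n'),\qquad p_j(n)\ge e^{-\Gamma j}\quad\text{for integers }j\ge|n|,\label{super}\\
U_s^{\theta'}\ge e^{-2\pi s\|\theta-\theta'\|}\,U_s^\theta\quad\text{entrywise}.\label{lip}
\end{gather}

Let $J_{x,T}$ be the restriction of $J_x$ to $\{1,\dots,T\}$. The next lemma is a diamagnetic inequality with a gain.

\begin{lem}\label{gap}
We have $J_x\le E_*$. Let $l\in\Z^d\setminus\{0\}$ and $s>0$. If $T\|l\cdot\omega\|\le\frac18$ and $\|l\cdot x\|\ge2T\|l\cdot\omega\|$, then
\[
E_*-J_{x,T}\ge\frac{2p_s(l)}s\,\|l\cdot x\|^2 .
\]
\end{lem}

\begin{proof}
For a finitely supported unit vector $f$ put $\phi(\theta)=\sum_tf(t)\ee(t\theta)$. This transform carries $J_x$ to
\[
(\hat J_x\phi)(\theta)=\cos2\pi\theta\,\phi(\theta)+\varepsilon\sum_{|n|=1}\ee(n\cdot x)\phi(\theta+n\cdot\omega).
\]
The map $\phi\mapsto u_\theta=(\ee(n\cdot x)\phi(\theta+n\cdot\omega))_n$ intertwines $\hat J_x$ with $H(\theta)$. Cut $u_\theta$ off to $\Lambda_N$, integrate the quadratic form of $H(\theta)$ in $\theta$, and let $N\to\infty$. This gives $\hat J_x\le E_*$. The intertwining also gives
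\[
\langle\phi,e^{s(\hat J_x-E_*)}\phi\rangle=\sum_n\ee(n\cdot x)\int U_s^\theta(0,n)\,\overline{\phi(\theta)}\,\phi(\theta+n\cdot\omega)\,d\theta .
\]

Put $\tau=p_s(l)$ and write $U_s^\theta(0,n)=R^\theta(n)+\tau1_{\{n=\pm l\}}$, so that $R^\theta\ge0$. Set
\[
\zeta=\ee(l\cdot x)\int\overline{\phi(\theta)}\phi(\theta+l\cdot\omega)\,d\theta=\sum_t|f(t)|^2\,\ee(l\cdot(x+t\omega)),
\]
\[
X=\sum_n\int R^\theta(n)\,|\phi(\theta)|\,|\phi(\theta+n\cdot\omega)|\,d\theta .
\]
Then $\langle\phi,e^{s(\hat J_x-E_*)}\phi\rangle\le X+2\tau\operatorname{Re}\zeta$. The same formula, with $x=0$ and $|\phi|$ in place of $\phi$, gives $1\ge X+2\tau|\zeta|$. Since $1-e^{-sy}\le sy$, we conclude that
\[
s\langle f,(E_*-J_x)f\rangle\ge2\tau(|\zeta|-\operatorname{Re}\zeta).
\]

Now let $f$ be supported in $\{1,\dots,T\}$. The points $l\cdot(x+t\omega)$ lie within $\min(\frac18,\frac12\|l\cdot x\|)$ of $l\cdot x$. So $\zeta=|\zeta|\ee(y)$ with $|\zeta|\ge2^{-1/2}$ and $\|y\|\ge\frac12\|l\cdot x\|$. As $1-\cos2\pi y\ge8\|y\|^2$, we get $|\zeta|-\operatorname{Re}\zeta\ge\|l\cdot x\|^2$.
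\end{proof}

\subsection{A criterion for a positive Lyapunov exponent}

\begin{prop}\label{crit}
If $L(E_*)=0$, then $p_s(l)\le C\Gamma s\,\|l\cdot\omega\|^{1/3}$ for all $l\ne0$ and $s\ge1$.
\end{prop}

\begin{proof}
The operator $J_x$ has no finitely supported eigenvector. So the matrix $M_T(x)=2(E_*-J_{x,T})$ is positive definite. Its eigenvalues are at most $\Theta=4+8d$; let $\mu_T(x)$ be the smallest. Put
\[
D_T(x)=\det M_T(x),\qquad L_T=\frac1T\int\log D_T(x)\,dx .
\]
Since $D_T$ is an entry of the transfer matrix, $L(E_*)\ge\limsup_TL_T$. The transfer matrix has determinant one, which means
\begin{equation}\label{wr}
D_T(x)D_T(x+\omega)=1+D_{T+1}(x)D_{T-1}(x+\omega)\ge1 .
\end{equation}
The identity holds at every energy, and the inequality holds at every energy $E\ge J_{x,T+1}$. In particular $D_T\ge\Theta^{-T}$, and so $\mu_T\ge\Theta^{-2T}$.

\smallskip
{\bf Step 1: doubling the scale.}
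Let $g$ be the last diagonal entry of $M_T(x)^{-1}$, and $g'$ the first diagonal entry of $M_T(x+T\omega)^{-1}$. The Schur complement formula gives
\[
\frac{D_{2T}(x)}{D_T(x)D_T(x+T\omega)}=1-gg'=\frac g{M_{2T}(x)^{-1}(T,T)}\ge\frac{\mu_{2T}(x)}\Theta .
\]
Let $T\ge2^{12}$. Since $d\ge2$, Dirichlet's theorem gives $l'\ne0$ with $|l'|\le2T^{2/3}$ and $\|l'\cdot\omega\|\le T^{-4/3}$. Apply Lemma \ref{gap} on the interval of length $2T$, with $l'$ and $s=|l'|$, and use \eqref{super}. We get
\[
\log(\Theta/\mu_{2T}(x))\le C\Gamma T^{2/3}\qquad\text{if }\|l'\cdot x\|\ge4T^{-1/3}.
\]
The remaining $x$ form a set of measure $8T^{-1/3}$, on which $\log(\Theta/\mu_{2T})\le CT$. Hence $L_{2T}\ge L_T-C\Gamma T^{-1/3}$. Iterating,
\begin{equation}\label{LT}
L(E_*)\ge L_T-C\Gamma T^{-1/3}\qquad(T\ge2^{12}).
\end{equation}

{\bf Step 2: the initial scale.}
We may assume that $\|l\cdot\omega\|\le2^{-16}$, since otherwise the claim is trivial. Put
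\[
T=\Big\lfloor\frac1{8\|l\cdot\omega\|}\Big\rfloor-1,\qquad t=\frac{p_s(l)}{8s}.
\]
If $\|l\cdot x\|\ge\frac14$, Lemma \ref{gap} gives $J_{x,T+1}\le E_*-t$. So \eqref{wr} applies at the energy $E_*-t$. Raising the energy to $E_*$ multiplies every eigenvalue of the two $T\times T$ matrices by at least $e^{2t/\Theta}$. Thus
\[
D_T(x)D_T(x+\omega)\ge e^{4tT/\Theta}
\]
on a set of measure $\frac12$. Using \eqref{wr} on the complement, we get $L_T\ge t/\Theta$. If $L(E_*)=0$, then \eqref{LT} gives $t\le C\Gamma T^{-1/3}$, as required.
\end{proof}

\subsection{The gain from one resonance}
The bound \eqref{super} loses a factor $p_s(l)$ for each jump by $l$. The next lemma recovers a large factor $\mu$ per jump when $l\cdot\omega$ is close to an integer.

\begin{lem}\label{gain}
Let $l\ne0$, $s\ge1$ and $0<\tau\le\frac12p_s(l)$. Let $\mu\ge6$ be an even integer with $\mu\tau\le1$. Let $j\ge s\mu$ be an integer such that $\{n\cdot\omega:|n|\le j\}$ is $(s\mu)^{-1}$-dense in $\T$ and $30j^2\|l\cdot\omega\|\le1$. Then, for some $1\le s'\le4j^2$,
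\[
p_{s'}(jl)\ge\big(\mu\tau e^{-C\Gamma}\big)^j .
\]
\end{lem}

\begin{proof}
Let $S(a,b)=1_{\{b=a+l\}}$, and put $R^\theta=U_s^\theta-\tau(S+S^{-1})$. This matrix is symmetric, it satisfies $SR^\theta=R^{\theta+l\cdot\omega}S$, and $R^\theta\ge\frac12U_s^\theta\ge0$ entrywise. By \eqref{lip}, for $0\le i\le j$ we have the entrywise bound
\begin{equation}\label{Rlip}
R^{\theta+il\cdot\omega}\ge\big(1-4\pi sj\|l\cdot\omega\|\big)R^\theta\ge\Big(1-\frac1{2\mu}\Big)R^\theta .
\end{equation}

Put $M=\mu j$. Expand $(U_s^\theta)^{M+j}$, and keep only the words with $M$ letters $R^\theta$ and $j$ letters $\tau S$. There are $\binom{M+j}j\ge\mu^j$ of them. In each word, move all factors $S$ to the right and use \eqref{Rlip}. This gives
\begin{equation}\label{words}
U^\theta_{s(M+j)}(0,jl)\ge(\mu\tau)^je^{-j}\,(R^\theta)^M(0,0).
\end{equation}

We next find a phase at which the last factor is not too small. Put $\rho=\lceil3ds\mu\rceil\le4dj$. Take a finitely supported unit vector $\psi$ with $\langle\psi,H(0)\psi\rangle>E_*-d/\rho$. A random tiling of $\Z^d$ by cubes of side $\rho$ cuts each bond with probability $1/\rho$. Hence some cube supports a unit vector $f$ with $\langle f,H(0)f\rangle\ge E_*-3d/\rho$. It follows that
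\[
\langle f,R^0f\rangle\ge1-\frac{3ds}\rho-2\tau\ge1-\frac3\mu .
\]
Since $M$ is even, Jensen's inequality gives $\langle f,(R^0)^Mf\rangle\ge e^{-6j}$. The operator $(R^0)^M$ is positive semidefinite, so its trace over the cube is at least $e^{-6j}$. Thus one of its diagonal entries is at least $\rho^{-d}e^{-6j}$. By covariance, $(R^{\theta_0})^M(0,0)\ge e^{-Cj}$ for some $\theta_0$.

Finally, let $\theta$ be arbitrary. Choose $|n|\le j$ with $\|\theta+n\cdot\omega-\theta_0\|\le(s\mu)^{-1}$. We go from $0$ to $n$, then to $n+jl$, and then to $jl$. With $s'=s(M+j)+2j\le4j^2$, the bounds \eqref{super} and \eqref{lip} give
\[
U_{s'}^\theta(0,jl)\ge p_j(n)\,U^{\theta+n\cdot\omega}_{s(M+j)}(0,jl)\,p_j(-n)\ge e^{-2\Gamma j-4\pi j}\,U^{\theta_0}_{s(M+j)}(0,jl).
\]
Now apply \eqref{words} at $\theta_0$.
\end{proof}

\subsection{Proof of Theorem \ref{neg} and Corollary \ref{iff}}

\begin{proof}[Proof of Theorem \ref{neg}]
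We may assume that $\nu\ge1$. For $0<y<1$, the first continued fraction denominator of $\omega_2$ exceeding $2/y$ is at most $\gamma^{-1}(2/y)^\nu$. Hence
\begin{equation}\label{dense}
\{k\omega_2:|k|\le Cy^{-\nu}\}\text{ is $y$-dense in }\T .
\end{equation}

{\bf Step 1: $L(E_*)=0$ implies $\Br(\omega_1)\le C\Gamma$.}
Let $q_k$ be the denominators of $\omega_1$, and $e_1=(1,0,\dots,0)$. Put $\varsigma=\frac1{12\nu}$. Let $C_3=C_3(d,\gamma,\nu)$ be large, and call $k$ \emph{Liouville} if $q_{k+1}\ge(\Gamma q_k)^{C_3}$. Since $q_{k+2}\ge2q_k$, the other indices contribute at most $C\Gamma$ to $\Br(\omega_1)$.

We go through the Liouville indices in increasing order. On reaching $k$, write $q=q_k$ and $Q=q_{k+1}$. We maintain numbers $a$, $s_0$ and an integer $\ell$ with
\begin{equation}\label{state}
p_{s_0}(\ell e_1)\ge e^{-a\ell},\qquad1\le\ell\le q^{1/2},\qquad1\le s_0\le q .
\end{equation}
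Initially $\ell=s_0=1$ and $a=\Gamma$. Since $p\le1$, we always have $a\ge0$.

Write $q=i\ell+r$ with $0\le r<\ell$, and put $s=is_0+r\in[1,2q^2]$. By \eqref{super},
\[
p_s(qe_1)\ge2\tau,\qquad\tau:=\tfrac12e^{-aq-\Gamma\ell}.
\]
We have $\|q\omega_1\|\le1/Q$. So Proposition \ref{crit} gives $\tau\le C\Gamma q^2Q^{-1/3}\le Q^{-1/4}$.

Choose an even $\mu\in[\frac12Q^\varsigma,Q^\varsigma]$, and put $j=\lfloor Q^{1/4}\rfloor$. If $C_3$ is large, then $\mu\ge6$, $\mu\tau\le1$ and $(s\mu)^\nu\le Q^{1/6}$. With \eqref{dense}, this verifies all hypotheses of Lemma \ref{gain} for $l=qe_1$. We obtain $p_{s'}(jqe_1)\ge e^{-a'jq}$, where
\[
a'=a+C\Gamma q^{-1/2}-\varsigma\,\frac{\log Q}q .
\]
Moreover $jq\le Q^{1/2}$ and $s'\le4j^2\le Q$. So $(a',s',jq)$ satisfies \eqref{state} at the next Liouville index, and $a'\ge0$. Summing the increments gives
\[
\varsigma\sum_{k\text{ Liouville}}\frac{\log q_{k+1}}{q_k}\le\Gamma+C\Gamma\sum_kq_k^{-1/2}\le C\Gamma .
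\]

{\bf Step 2: absence of eigenvalues.}
By Step 1, the hypothesis of the theorem implies $L(E_*)>0$. By Bourgain's continuity theorem, $L>0$ on an open interval containing $E_*$.

Suppose that $H(\theta)u=Eu$ with $0\ne u\in\ell^2$, and put $\hat u(x)=\sum_nu(n)\ee(n\cdot x)$. For almost every $x$, the sequence $f_x(t)=\ee(t\theta)\hat u(x+t\omega)$ solves $J_xf_x=Ef_x$. The quantity $|f_x(t)|+|f_x(t+1)|$ is a fixed measurable function evaluated at $x+t\omega$, and this function is nonzero on a set of positive measure. By Poincar\'e recurrence, for almost every $x$ in that set $f_x$ neither grows nor decays exponentially as $t\to+\infty$. Oseledets' theorem gives $L(E)=0$.

So the interval contains no eigenvalue. It meets the spectrum of every $H(\theta)$, and therefore carries continuous spectrum.
\end{proof}

For $\varepsilon>\frac12$, Herman's inequality \cite{Her83} gives $L(E)\ge\log2\varepsilon>0$ for all $E$. The argument of Step 2 then excludes all eigenvalues, for any $\omega$.

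\begin{proof}[Proof of Corollary \ref{iff}]
Condition \eqref{rel} implies the Diophantine condition on $\omega_2$. So (ii) follows from Theorem \ref{neg} and the preceding remark. It also implies
\[
\Psi(K)\le\max(\gamma^{-1}K^\nu,2q_{k+1})\qquad\text{for }q_k\le K<q_{k+1}.
\]
Summing over $K=2^i$ gives $\B(\omega)\le C+2\Br(\alpha)$. So (i) follows from Theorem \ref{AL} and \eqref{smallcos}.
\end{proof}

\appendix
\section{}

\begin{lem}\label{CH}
\begin{itemize}
\item[(i)] Let $X$ be an element of a Banach algebra with unit $I$. Suppose that $\prod_{i=1}^r(X-\mu_i)=0$, where $0<|\mu_i|\le\Xi$, and that $\|X\|\le\Xi$. Then
\[
\|X^{-1}\|\le2^r\|I\|\,\Xi^{r-1}\Big/\prod_i|\mu_i| .
\]
\item[(ii)] Let $X,X'$ be $m\times m$ matrices of norm at most $\Xi$, where $\Xi\ge1$. Then each eigenvalue of $X'$ is within $C(m)\,\Xi\,\|X-X'\|^{1/m}$ of an eigenvalue of $X$.
\end{itemize}
\end{lem}

\begin{proof}
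For (i), expand the product, solve for the constant term, and factor out $X$. For (ii), let $\lambda$ be an eigenvalue of $X'$. Then
\[
|\det(\lambda-X)|=|\det(\lambda-X)-\det(\lambda-X')|\le C(m)\,\Xi^{m-1}\|X-X'\|,
\]
and the left side is the product of the distances from $\lambda$ to the eigenvalues of $X$.
\end{proof}

In Section \ref{secNF}, part (i) is applied with the characteristic polynomial, by the Cayley--Hamilton theorem.

\begin{thebibliography}{LWYZ26}
\bibitem[AJ10]{AJ10} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. 12 (2010).
\bibitem[Amo09]{Amo09} S. Hadj Amor, \emph{H\"older continuity of the rotation number for quasi-periodic co-cycles in $SL(2,\R)$}, Comm. Math. Phys. 287 (2009).
\bibitem[AYZ17]{AYZ17} A. Avila, J. You and Q. Zhou, \emph{Sharp phase transitions for the almost Mathieu operator}, Duke Math. J. 166 (2017).
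\bibitem[Bou00]{Bou00} J. Bourgain, \emph{H\"older regularity of integrated density of states for the almost Mathieu operator in a perturbative regime}, Lett. Math. Phys. 51 (2000).
\bibitem[Bou02]{Bou02} J. Bourgain, \emph{On the spectrum of lattice Schr\"odinger operators with deterministic potential. II}, J. Anal. Math. 88 (2002).
\bibitem[Bou05]{Bou05} J. Bourgain, \emph{Positivity and continuity of the Lyapounov exponent for shifts on $\T^d$ with arbitrary frequency vector and real analytic potential}, J. Anal. Math. 96 (2005), 313--355.
\bibitem[CD93]{CD93} V. Chulaevsky and E. Dinaburg, \emph{Methods of KAM-theory for long-range quasi-periodic operators on $\Z^\nu$. Pure point spectrum}, Comm. Math. Phys. 153 (1993).
\bibitem[CM12]{CM12} C. Chavaudret and S. Marmi, \emph{Reducibility of cocycles under a Brjuno--R\"ussmann arithmetical condition}, arXiv:1107.4704.
\bibitem[CSZ22]{CSZ22} H. Cao, Y. Shi and Z. Zhang, \emph{Quantitative Green's function estimates for lattice quasi-periodic Schr\"odinger operators}, arXiv preprint, September 2022.
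\bibitem[CSZ26]{CSZ26} H. Cao, Y. Shi and Z. Zhang, \emph{Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators}, arXiv:2603.07180.
\bibitem[Dav94]{Dav94} A. M. Davie, \emph{The critical function for the semistandard map}, Nonlinearity 7 (1994).
\bibitem[Eli92]{Eli92} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
\bibitem[FSW90]{FSW90} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one-dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990).
\bibitem[GJ]{GJ} L. Ge and S. Jitomirskaya, \emph{Intrinsic symplectic structure and sharp arithmetic universality}, preprint.
\bibitem[GS08]{GS08} M. Goldstein and W. Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. 18 (2008).
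\bibitem[GY20]{GY20} L. Ge and J. You, \emph{Arithmetic version of Anderson localization via reducibility}, Geom. Funct. Anal. 30 (2020).
\bibitem[GYZ22]{GYZ22} L. Ge, J. You and X. Zhao, \emph{H\"older regularity of the integrated density of states for quasi-periodic long-range operators on $\ell^2(\Z^d)$}, Comm. Math. Phys. 392 (2022).
\bibitem[GYZ24]{GYZ24} L. Ge, J. You and Q. Zhou, \emph{Sharp spectral gaps, arithmetic localization, and reducibility via resonance analysis}, arXiv:2407.05490.
\bibitem[Han19]{Han19} R. Han, \emph{Shnol's theorem and the spectrum of long range operators}, Proc. Amer. Math. Soc. 147 (2019).
\bibitem[Her83]{Her83} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).
\bibitem[HWZ20]{HWZ20} X. Hou, J. Wang and Q. Zhou, \emph{Absolutely continuous spectrum of multifrequency quasiperiodic Schr\"odinger operator}, arXiv:2004.04409.
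\bibitem[HY12]{HY12} X. Hou and J. You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012).
\bibitem[JL18]{JL18} S. Jitomirskaya and W. Liu, \emph{Universal hierarchical structure of quasiperiodic eigenfunctions}, Ann. of Math. 187 (2018).
\bibitem[LWYZ26]{LWYZ26} X. Li, Z. Wang, J. You and Q. Zhou, \emph{Transfer operators, canonical center dynamics, and spectral applications for long-range operators}, arXiv:2606.29154.
\bibitem[Sin87]{Sin87} Ya. G. Sinai, \emph{Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential}, J. Statist. Phys. 46 (1987).
\bibitem[Yoc95]{Yoc95} J.-C. Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques}, Ast\'erisque 231 (1995).
\bibitem[YY26]{YY26} J. Ye and J. You, \emph{Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states}, arXiv:2611.15014.
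\end{thebibliography}
\end{document}
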